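\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\def\Adm{\mathcal{A}dm}
\def\barM{\overline{\mathcal{M}}}
\def\cR{\mathcal{R}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\fH{\mathfrak{H}}
\def\sB{\mathsf{B}}
\def\sD{\mathsf{D}}
\def\sE{\mathsf{E}}
\def\sG{\mathsf{G}}
\def\sH{\mathsf{H}}
\def\sL{\mathsf{L}}
\def\sQ{\mathsf{Q}}
\def\pt{\mathsf{p}}
\def\reg{\operatorname{reg}}
\DeclareMathOperator{\Qmod}{Qmod}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
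\numberwithin{equation}{section}

\begin{document}

\title{$d$-elliptic loci in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge2$, we prove that the classes of admissible covers of genus 1 curves, summed over the degree, form a quasimodular form with values in the Chow ring of $\barM_g$. This was conjectured by Lian, who proved it for $g=2,3$. The result extends to arbitrary ramification, marked ramification points, and tautological conditions on the target. The proof uses the Gromov--Witten theory of the family of orbifolds $[E/\pm1]$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g\ge2$, and let $\Adm_{g/1,d}$ be the Harris--Mumford stack \cite{hm} of degree $d$ admissible covers of a genus 1 curve by a genus $g$ curve, simply branched over $2g-2$ ordered points. The pointed target and the stabilized source give morphisms
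\[
\barM_{1,2g-2}\xleftarrow{\ \psi_{g/1,d}\ }\Adm_{g/1,d}\xrightarrow{\ \pi_{g/1,d}\ }\barM_g .
\]
By Dijkgraaf \cite{dijkgraaf}, the generating series of the degrees of $\psi_{g/1,d}$ lies in the ring $\Qmod=\bC[E_2,E_4,E_6]$ of quasimodular forms. Lian \cite{lian} computed the classes of $\pi_{g/1,d}$ for $g=2,3$, found them to be quasimodular too, and conjectured the same in every genus \cite[Conjecture 1]{lian}. We prove the conjecture.

\begin{thm}\label{main}
For all $g\ge2$,
\[
\sum_{d\ge1}(\pi_{g/1,d})_*(1)\,q^d\in A^{g-1}(\barM_g)\otimes\Qmod .
\]
\end{thm}

The closest earlier result in arbitrary genus is due to Garc\'ia--Greer--Iribar L\'opez \cite{ggi}. They show that the $d$-elliptic loci give a cusp form with values in the cohomology of the open moduli space $\mathcal M_g$. They deduce this from a theorem on $\mathcal A_g$, also proved by Yao \cite{yao}. For a fixed target, Okounkov--Pandharipande \cite{okp} proved quasimodularity of the Gromov--Witten invariants, and Oberdieck--Pixton \cite{op} that of the Gromov--Witten classes. Oberdieck \cite{ob} has conjectured an analogue for families of abelian varieties, and asks whether it survives when the target degenerates. Theorem \ref{main} includes the degenerations of both source and target, and it holds modulo rational equivalence.

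We in fact allow any ramification. Let $\mu=(\mu^1,\dots,\mu^b)$ be tuples of positive integers, with $n\ge1$ entries in all, such that $\sum_{i,j}(\mu^i_j-1)=2g-2$. Let $\Adm_{g/1,d}(\mu)$ parametrize admissible covers of stable curves $(E,y_1,\dots,y_b)$ of genus 1 with marked points of ramification indices $\mu^i_j$ over $y_i$. The other points over $y_i$ are unmarked and unramified. Write $\pi_d$ and $\psi_d$ for the maps to $\barM_{g,n}$ and $\barM_{1,b}$.

\begin{thm}\label{general}
For all $g\ge1$, all $\mu$, and every tautological class $\alpha\in A^*(\barM_{1,b})$,
\[
\sum_{d\ge1}\pi_{d*}\psi_d^*(\alpha)\,q^d\in A^*(\barM_{g,n})\otimes\Qmod .
\]
\end{thm}

Theorem \ref{main} follows by taking $\mu^i=(2)$ and $\alpha=1$, and forgetting the markings.

The method is to replace $E$ by the \emph{pillowcase} $[E/\pm1]$. Unlike $E$, it receives non-constant maps from rational curves, and these let us compare covers of different degrees. A map to the pillowcase induces a double cover of the source, and maps to $E$ are recovered where this cover is trivial. Let $Z$ be the system of Gromov--Witten classes of the family of all pillowcases, viewed on moduli spaces of double covers. There are three steps.
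\begin{itemize}
\item The classes $Z$ satisfy the splitting axiom up to an error coming from the singular pillowcases. We show that the error is quasimodular, and that its derivative in $E_2$ is the splitting error of an explicit quasimodular system $W$.
\item A vanishing theorem for classes with many symmetric markings turns the splitting relations into a linear differential system which is nonsingular at $q=0$.
\item Using $W$, we make $\SL_2(\bZ)$ act on the solutions of the relations. The element $\tau\mapsto\tau+1$ acts trivially, and hence so does the whole group.
\end{itemize}

Several ideas are borrowed. The graph sums and the shape of the anomaly equation follow \cite{op}, and numerical graph sums for torus and pillowcase covers were studied by Goujard--M\"oller \cite{gm,gm2}. Milanov--Ruan--Shen \cite{mrs} obtained cycle-valued modular forms for fixed elliptic orbifolds by reconstruction from genus 0. Our use of homogeneity is modelled on Teleman's \cite{teleman}. The return from stable maps to admissible covers is a version of the relative/absolute correspondence of \cite{mp}.

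Section \ref{prelim} fixes notation and lists the facts on virtual classes that we use. Section \ref{aux} contains two vanishing statements and the structure of the classes of half a pillowcase. The splitting errors are computed in \S\ref{family}, and $Z$ is shown to be quasimodular in \S\ref{rigid}. Theorem \ref{general} is deduced in \S\ref{final}.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}

The ground field is $\bC$, and Chow groups have complex coefficients. We identify the Chow groups of a Deligne--Mumford stack with those of its coarse space, and treat quotient singularities as smooth. The letter $\pi$ denotes a map forgetting markings.

Let $X$ be smooth and proper, let $X'\subset X$ be closed, and let $\widetilde X'\to X'$ be a surjection from a smooth proper space. A class \emph{vanishes on $X'$} if its pullback to $\widetilde X'$ is zero. Excision and the projection formula give the following.

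\begin{lem}\label{support}
A correspondence from $X$ which restricts to zero over $X\setminus X'$ factors through pullback to $\widetilde X'$.
\end{lem}

A \emph{quasi-polynomial} on $\bZ^n\times(\bZ/2)^m$ is a finite sum of polynomials multiplied by characters with values $\pm1$. Derivatives act on the polynomial factors. In one variable, $\reg\sum_{k\ge1}f(k)$ is the zeta-regularized sum. We let $\beta(f)$ be the coefficient of $a$ in $\sum_{k=0}^{a-1}f(k)$, regarded as a polynomial in the even integer $a$. For $\eta=\pm1$,
\begin{equation}\label{beta}
\beta(1)=1,\qquad\beta((-1)^k)=0,\qquad\beta(\eta^kk^j)=-j\reg\sum_{k\ge1}\eta^kk^{j-1}\quad(j\ge2).
\end{equation}

\subsection{Stable maps and double ramification cycles}

Our targets are families of nodal orbifold curves, possibly with relative points. We use stable maps to expansions of the target and the degeneration formula \cite{li,af}, together with the following standard facts.

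\begin{enumerate}[(V1)]
\item The obstruction theory is relative to a toroidal stack recording the source, the expansion, and the ramification at the nodes. A divisor supported on the boundary of this stack may therefore be expanded in boundary components, which are of two kinds. On the first, the source has a node over the smooth locus of the target; the virtual class is that of maps from the normalization, cut by the diagonal. On the second, the target has a new node, and we get a term of the degeneration formula. At a node of ramification index $k$ the smoothing parameters satisfy $t_{\rm source}^k=t_{\rm target}$. Hence a node of the stabilized source which comes from a chain of $r$ such nodes contributes that term with multiplicity $r/k$.

\item After pushforward to the moduli of curves and the base of the family, the class for a disconnected source is the product of the classes of its components. Without evaluation insertions, the class of maps to a genus 1 curve, or to $\bP^1$ relative to $0$ and $\infty$, pushes forward to zero, because the map can be translated. So does the class of rubber maps with two or more components other than trivial cylinders (cf.\ \cite{op}). With one such component, one gets a double ramification cycle.

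\item The double ramification cycle $\DR_g(w)\in A^g(\barM_{g,n})$ is a polynomial of degree at most $2g$ on the hyperplane $\sum w_i=0$ \cite{pixton,spelier,bmp}. Its pushforward under forgetting a marking of weight $a$ is divisible by $a^2$ \cite[Theorem 7.1(a)]{bmp}.
\end{enumerate}

\subsection{Admissible double covers}

Let $\cR_{g,n}=\barM_{g,n}(B\mu_2)$ be the stack of possibly disconnected admissible double covers $\widetilde C\to C$ \cite{acv}. A marking is a \emph{branch marking} if the cover is branched there, and is \emph{ordinary} otherwise. A node is \emph{twisted} if the cover is branched there. We write $m$ for the number of branch markings, and put
\[
\wt=2g-2+m .
\]
A \emph{leg} is an ordinary marking with a chosen preimage in $\widetilde C$. The pushforward which glues legs along their chosen preimages is $\gl_*$.

A \emph{gluing map} $\xi$ identifies two ordered markings $x,y$ of a stable curve with one or two components, producing a connected curve. Thus the gluing maps cover each boundary divisor of $\barM_{g,n}$ twice. For $\alpha\in A^*(\cR_{g,n})$, let $\xi^*\alpha$ be the Gysin pullback along $\xi$, pushed forward to the space of double covers of the normalization. The equation $\xi^*\alpha=0$ says that $\alpha$ vanishes where the node is twisted, and that where it is untwisted the pullback of $\alpha$ changes sign with the gluing of the sheets. We let $\xi_*$ glue two ordinary markings, averaging over the two gluings of the sheets.

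For $g\ge1$, let $\barM^\flat_{g,n}$ be Hassett's space \cite{hassett} in which all markings have small weight. Markings may collide, and there are no rational tails. Let $\cR^\flat_{g,n}$ be its normalization in $\cR_{g,n}$. Over smooth curves, $\cR^\flat_{g,n}$ parametrizes square roots of the line bundle of the branch markings. It is branched only over the nodal locus, so it has quotient singularities. Pushforward to these spaces is written $\alpha\mapsto\alpha^\flat$.

\subsection{Quasimodular forms}\label{qmod}

Let $G_2(q)=-\frac1{24}+\sum_{d\ge1}\sigma_1(d)q^d$ and $D=q\frac{d}{dq}$. Until \S\ref{final}, we set $q=e^{\pi i\tau}$ with $\tau$ in the upper half-plane $\fH$, and let $\sQ$ be the ring of quasimodular forms for $\Gamma(2)$. Let $\delta$ be the derivation of $\sQ$ which kills modular forms and has $\delta G_2(q^k)=1/k$ for $k=1,2,4$. On forms of weight $k$ we have $[\delta,D]=-2k$.

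Put $\widehat f=e^{Y\delta}f$. If $f$ has weight $k$, then $\widehat f$ transforms under $\Gamma(2)$ with weight $k$ for the action
\[
(\tau,Y)\mapsto\Bigl(\frac{a\tau+b}{c\tau+d},\ (c\tau+d)^2Y+\frac{c(c\tau+d)}{2\pi i}\Bigr).
\]
In weight $k$, the operators $\delta$ and $D$ become $\partial_Y$ and $\widehat D=D-2kY+2Y^2\partial_Y$. Both commute with the action of $\SL_2(\bZ)$ on $\cO(\fH)[Y]$.

\section{Auxiliary computations}\label{aux}

\subsection{Classes with many symmetric markings}

Part (b) of the next lemma is a cycle-theoretic form of the vanishing of the cohomology of high symmetric powers of a non-trivial rank one local system, familiar from Deligne's approach to geometric class field theory.

\begin{lem}\label{vanish}
Fix $g,n\ge1$ and $c\ge0$, and let $N$ be large. Let $\alpha$ be a class which is symmetric in the last $N$ of $n+N$ markings. Then $\alpha=0$ in each of the following cases.
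\begin{enumerate}[(a)]
\item $\alpha\in A^c(\barM^\flat_{g,n+N})$ vanishes on the nodal locus and on the diagonal $x_1=x_{n+1}$.
\item $\alpha\in A^*(\cR^\flat_{g,n+N})$, the last $N$ markings are branch markings, $\xi^*\alpha=0$ on every nodal divisor, and $\alpha$ pushes forward to zero on $\barM^\flat_{g,n+N}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $X$ for the space, $X^\circ$ for the locus of smooth curves, and $\Pi\in A_*(X\times X)$ for the symmetrizer, so that $\Pi\alpha=\alpha$. The restriction of $\Pi$ to $X^\circ\times X$ descends to $X^\circ/S_N\times X$.

(a) The space $X^\circ/S_N$ is a projective bundle over the universal Jacobian $J$ of $n$-pointed curves. The divisor where one of the $N$ points equals $x_1$ is a relative hyperplane. By the projective bundle formula, $\Pi|_{X^\circ\times X}$ is the sum of a cycle supported over this divisor and the pullback of a cycle of dimension $\dim J$ on $J\times X$. The closure of the first kills $\alpha$. The closure of the second has image of dimension at most $\dim J$ in the second factor, so it kills $\alpha$ once $\dim X-c>\dim J$. Now apply Lemma \ref{support}.

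(b) We first show that $\alpha$ vanishes on every nodal stratum, starting from the deepest. We may assume that all nodes are untwisted, and we choose preimages of their branches. Changing one of these choices changes the sign of the pullback of $\alpha$.

The number of vertices other than rational bridges, and their valences, are bounded in terms of $g$. So some vertex, of genus $h$ and valence $k$, carries $N'\ge 2h-1+k$ of the symmetric markings. Modulo $S_{N'}$, the open moduli space of this vertex parametrizes the remaining pointed curve, a line bundle $L$, nonzero vectors $r_j\in L|_{p_j}$ at the $k$ branches, and a section
\[
s\in H^0\bigl(L^2(-\text{other branch markings})\bigr),\qquad s(p_j)=r_j^2 .
\]
By the bound on $N'$, this is an affine bundle over a torus bundle over the Picard stack. Its Chow groups, even after taking the product with another space, are therefore pulled back from the Picard stack. Thus the involution $\iota\colon r_1\mapsto-r_1$ acts trivially on them. If $\Pi'$ is the symmetrizer of $S_{N'}$, then $\Pi'(1-\iota)$ restricts to zero over the open stratum, so it kills the pullback of $\alpha$ by Lemma \ref{support}. It also doubles this pullback, which is therefore zero.

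Finally, $X^\circ/S_N$ is the pullback of the projective bundle in (a) along a translate of multiplication by 2 on $J$. Pullback by this map is bijective on the Chow groups of $J\times X$ \cite{dm}. Hence $\Pi|_{X^\circ\times X}$ is pulled back from $\barM^\flat_{g,n+N}\times X$. By Lemma \ref{support}, $\Pi\alpha$ depends only on the pushforward of $\alpha$, and so vanishes.
\end{proof}

\subsection{Covers of half a pillowcase}

Let $H=[\bP^1/\mu_2]$, where $\mu_2$ acts by $u\mapsto1/u$. We consider maps to $H$ relative to the image of $\{0,\infty\}$. Such a map gives a double cover $\widetilde C$ of the source and a function $u$ on $\widetilde C$.

A \emph{weight vector} $w$ assigns an integer to each leg and an element of $\bZ/2$ to each branch marking; let $|w|\in\bZ/2$ be its sum. Let $A(w)$ be the pushforward, to the moduli space of double covers with legs, of the virtual class of maps for which $u$ has a pole of order $w_j$ at each leg and the value $(-1)^{w_j}$ at each branch marking. A leg of weight 0 acts by pullback, and changing the preimage of a leg changes the sign of its weight. We have $A(w)=0$ if $|w|\ne0$, by the parity of the degree. By (V2), we also have $A(w)=0$ where the cover is trivial. At a twisted node the usual splitting holds:
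\begin{equation}\label{twisted}
\xi^*A(w)=2\sum_{\epsilon\in\bZ/2}A(w,\epsilon,\epsilon).
\end{equation}

By (V2), the divisors on which the target expands contribute only through \emph{two-level graphs} $\Phi$. Such a graph has one rubber vertex $v_0$ with trivial cover, whose two sheets lie at heights $\pm1$. The other vertices lie at height 0. Each edge joins $v_0$ to another vertex, or joins the two sheets of $v_0$, and carries an upward flow $k_e>0$. The flows and weights balance on each sheet of $v_0$. Let $[\Phi]$ be $\prod k_e/|\Aut\Phi|$ times the class glued from $\DR$ at $v_0$ and $A$ at the other vertices. Let $h_x$ be the height of a leg $x$.

The leading coefficient of $u$ at $x$ trivializes the $w_x$-th power of the cotangent line away from the boundary. As in \cite{bssz}, its divisor gives
\begin{equation}\label{psi}
w_x\psi_xA(w)=\sum_\Phi h_x[\Phi].
\end{equation}
The pullback of $A(w)$ along the map gluing two legs $x,y$ is
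\begin{equation}\label{cut}
\sum_{k\in\bZ}\sum_\Phi\tfrac12\bigl(|h_y-h_x|+\sgn(k)(h_y-h_x)\bigr)[\Phi],
\end{equation}
where $\Phi$ is a graph for the normalized curve, with weights $k,-k$ at $x,y$. Indeed, the terms with $k\ne0$ are those of the second kind in (V1). The term of the first kind is the locus $u(x)/u(y)=1$. It is linearly equivalent to half the sum of the zeros and poles of this ratio, which gives the term $k=0$.

The analogue of the next statement for the usual double ramification cycle is in \cite[\S6]{bmp}.

\begin{prop}\label{half}
The class $A(w)$ is a quasi-polynomial in $w$. There are homogeneous polynomials $A^{\rm top}$ of degree $\wt$ in the weights of the legs such that
\begin{equation}\label{top}
A(w)=\sum_\Gamma\frac1{|\Aut\Gamma|}\Bigl(\prod_e\frac12\reg\sum_{k_e\ge1}k_e\Bigr)\gl_*\prod_v\bigl(1+(-1)^{|w_v|}\bigr)A^{\rm top}(w_v).
\end{equation}
Here $\Gamma$ runs over stable graphs, and the two halves of an edge $e$ are legs of weights $k_e,-k_e$.
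\end{prop}

\begin{proof}
We use induction on $(g,m)$ in lexicographic order. For $(g,m)=(0,2)$ and $|w|=0$, the curve $\widetilde C$ is rational, $u$ exists uniquely, and there are no obstructions. So $A(w)$ is the fundamental class.

\emph{Step 1: the boundary.} Suppose that the proposition holds at all vertices of height 0 in \eqref{cut}. We claim that \eqref{cut} is a quasi-polynomial of degree at most $\wt$, and that its part of degree $\wt$ involves only the characters $1$ and $(-1)^{|w|}$.

Fix the graph, regard $xy$ as an edge, and choose a sheet of $v_0$. Let $k_e$ be the flow entering this sheet; it has the sign of the height of the sheet. Balancing reads $\sum n_ek_e=\sigma$. Here $\sigma$ is a signed sum of the weights on $v_0$, and $n_e$ is 2 for an edge between the sheets and 1 otherwise. Expand the vertex classes into monomials $\eta^kk^j$ in the flows, with $\eta=1$ when $n_e=2$. The sum for height $+1$ is then the coefficient of $z^\sigma$ in a product $R(z)$ of factors
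\[
\sum_{k>0}\eta^kk^{j+1}z^{n_ek}\quad(e\ne xy),\qquad\qquad
n_e\Bigl(\tfrac12\delta_{j0}+\sum_{k>0}\eta^kk^jz^{n_ek}\Bigr)\quad(e=xy).
\]
These are rational functions with poles in $\{\pm1\}$. The sum for height $-1$ is minus the coefficient of $z^\sigma$ in the expansion of $R$ at infinity. The total is
\[
-\sum_{\eta_0=\pm1}\Res_{z=\eta_0}R(z)z^{-\sigma}\frac{dz}z,
\]
which is a quasi-polynomial. Counting pole orders bounds its degree by
\[
2g(v_0)+\sum_{v\ne v_0}\wt_v+2\#\{\text{edges}\}-2=\wt .
\]
Equality requires every factor to have a pole at $\eta_0$, and every vertex to contribute its top degree. Each vertex is adjacent to $v_0$, so the character is then $\eta_0^{|w|}$. This proves the claim. The same claim for \eqref{twisted} is immediate. The residue computation also shows that the sum over flows in \eqref{psi} is a quasi-polynomial for each graph, provided that the vertex classes are.

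\emph{Step 2: finite differences.} Give the legs small Hassett weight and the branch markings weight $2/3$. Let $A'$ be the pushforward of $A$ to the normalization of this Hassett space in the space of double covers with legs. The contracted tails carry at most one branch marking. By \eqref{twisted}, \eqref{cut} and the case $(0,2)$, the restriction of $A$ to the divisor of such a tail is pulled back from the other component, where the weights on the tail are added.

Of the divisors over a diagonal, only the one with two markings on the tail survives pushforward. So restricting $A'$ to a diagonal adds the weights. By induction on the number of legs and Lemma \ref{support}, $A$ is the pullback of $A'$.

Let $p,p'\in\widetilde C$ be markings or conjugates of markings, and let $T_p$ add 1 to the weight at $p$. Then
\[
(T_p-T_{p'})^NA'(w)=\pi_*\bigl(A'(w,1^N)\cdot(p-p')^{\times N}\bigr).
\]
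For large $N$, the cycle $(p-p')^{\times N}$ vanishes over the locus of smooth connected covers. This is the nilpotence theorem of Voevodsky and Voisin \cite{voevodsky,voisin}, together with induction on the dimension of the base. By Lemma \ref{support}, the left side is obtained by fixed correspondences from the restrictions of $A(w,1^N)$ to the remaining boundary divisors. These involve only smaller $(g,m)$, so Step 1 applies.

Taking $p'$ conjugate to $p$, we see that a power of $T_p^2-1$ kills $A$. Thus $A$ is a quasi-polynomial.

\emph{Step 3: homogeneity.} Add a leg of even weight $a>0$, apply \eqref{psi} to it, and forget it. By (V3) and Step 1, the graphs in which $v_0$ remains stable contribute $O(a^2)$. In the others, $v_0$ is rational and trivalent. With $n$ the number of markings, we get modulo $a^2$
\begin{align*}
2a(2g-2+n)A={}&\sum_{\text{legs }j}\bigl((a+w_j)T_j^a+(a-w_j)T_j^{-a}\bigr)A\\
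&+\frac12\sum_{0<k<a}k(a-k)\sum_\xi\gl_*A(w,k,a-k).
\end{align*}
Put $Q(k)=\sum_\xi\gl_*A(w,k,-k)$. By \eqref{beta}, the coefficient of $a$ gives
\begin{equation}\label{euler}
\Bigl(\wt-\sum_jw_j\partial_{w_j}\Bigr)A=-\frac14\beta(k^2Q)=\frac14\reg\sum_{k\ge1}k(2+k\partial_k)Q .
\end{equation}
Define quasi-polynomials $\widetilde A$ recursively by \eqref{top}, with $\widetilde A(w_v)$ as the vertex factor. On a graph, the operator on the left of \eqref{euler} is the sum of the corresponding vertex operators and the edge operators $2+k_e\partial_{k_e}$. The edge terms add up to the right side of \eqref{euler}. By induction, $\widetilde A$ is homogeneous of degree $\wt$. In particular, it is the top degree part of $A$.

\emph{Step 4: characters.} A character other than $1$ and $(-1)^{|w|}$ takes different values at two markings $p,p'$. On the corresponding component of $\widetilde A$, the operator $(T_p-T_{p'})^N$ acts by $(\pm2)^N$ in top degree. By Steps 1 and 2, this component vanishes. Since $A$ vanishes for $|w|\ne0$, the two remaining components are equal.
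\end{proof}

\section{The family of pillowcases}\label{family}

\subsection{The classes}

Let $\mathcal E\to B$ be the universal double cover of a stable 4-pointed rational curve, branched at the four points. The coarse space of $B$ is $\bP^1$. Put $\cP=[\mathcal E/\pm1]$. The orbifold cohomology $V$ of a smooth fiber has a basis $1,\phi_1,\dots,\phi_4,\pt$, of degrees $0,\frac12,\dots,\frac12,1$, and its diagonal is
\[
\Delta=1\otimes\pt+\pt\otimes1+2\sum_k\phi_k\otimes\phi_k .
\]
Let $V_0$ be the span of $1$ and the $\phi_k$. For insertions in $V_0$, take the virtual class of degree $d$ maps to the fibers of $\cP\to B$, push it forward to $\cR_{g,n}\times B$, and sum with weight $q^d$. Write the result as
\[
F\times[B]+Z\times[\text{point}].
\]
Thus $F$ is the class for a fixed pillowcase. It has codimension $g-1+m/2$, and $Z$ has codimension one less.

A \emph{collection} $\Omega$ is a system of symmetric tensors $V_0^{\otimes n}\to A^*(\cR_{g,n})$, with the $\phi_k$ at the branch markings, in which inserting $1$ is pullback and $\Omega_{0,3}=F_{0,3}$. We extend it multiplicatively to disconnected curves. We \emph{define} an insertion of $\pt$ by inserting $\frac12\sum_k\phi_k\otimes\phi_k$ at two markings and applying $\xi^*$ for the rational tail which carries them. For $F$, this is the usual point insertion. Put
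\[
\sE\Omega=\bigl(\xi^*\Omega-\Omega(\dots,\Delta)\bigr)_\xi,\qquad
\sD\Omega=\pi_*\Omega(\dots,\pt),\qquad
\sG\Omega=\sum_\xi\xi_*\Omega(\dots,1,1).
\]
The splitting and divisor axioms say that $\sE F=0$ and $\sD F=DF$. The operator $\sG$ is an infinitesimal Givental transformation \cite{givental}.

A \emph{deformation} is a system $\Theta$, of the same codimension as $Z$, for which $F+\varepsilon\Theta$ is a collection, where $\varepsilon^2=0$. We write $\sE\Theta,\sD\Theta,\sG\Theta$ for the coefficients of $\varepsilon$. Thus $\sG$ glues $\Theta$ to itself or to a copy of $F$. We use $\sG$ in the same sense for other systems of classes.

\subsection{The singular fibers}

There are three singular fibers $\cP_c=H_0\cup H_1$, with $H_i\cong H$. Fix one, and choose the coordinate on $H_0$ so that $\phi_1$ lies at $u=1$. The dual graph of $\mathcal E_c$ is the circle $\mathbb R/2\bZ$, with $H_i$ at $i$. Define
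\begin{equation}\label{feynman}
P=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{k_e,r_e\ge1}\prod_ek_eq^{k_er_e}\,\gl_*\prod_vA(w_v).
\end{equation}
Here each vertex of the stable graph $\Gamma$ is assigned to one of the halves. An edge is a chain of $r_e$ nodes of index $k_e$, so it travels a distance $r_e$ on the circle. We require $r_e$ to be even exactly when both ends lie in the same half. The curve may be disconnected, and may have legs with given weights in given halves. Without legs, the degeneration formula says that $P=F$.

For a gluing map $\xi$, let $P^{xy}_{ij}(k,l)$ be this sum for the normalized curve, with $x,y$ legs of weights $k,l$ in $H_i,H_j$. We push it forward by forgetting the chosen preimages, so it is even in $k$ and in $l$. Define $P_i^x(k)$ in the same way when only $x$ is a leg. For the tail defining $\pt$, this gives the function $t_i(k)$ which is $1$ for even $k$ and $0$ for odd $k$. Set
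\[
U=P^{xy}-P^x\otimes t-t\otimes P^y,\qquad U'=\pi_*P^x\otimes t ,
\]
where in $U'$ the curve is connected and $\pi$ forgets its extra leg $x$.

For quasi-polynomials $f_{ij}(k,l)$, even in each variable, define
\begin{align*}
\sB(f)&=\sum_{i,j}b_{ij}f_{ij}(0,0)+\sum_{i,j,k,r}r\,q^{kr}f_{ij}(k,k),\\
\sB'(f)&=\sum_i\beta\bigl(f_{ii}(k,k)\bigr)-2\sum_{i,j,k,r}q^{kr}\frac{d}{dk}f_{ij}(k,k).
\end{align*}
Here and below such sums run over $k,r\ge1$ with $r\equiv i-j\pmod2$. The constants are $b_{ii}=-\frac1{12}$ and $b_{ij}=\frac1{24}$ for $i\ne j$. Finally, for even $a$ put $W_a=\pi_*\sum_iP^x_i(a)$, a polynomial in $a$. Summing over the singular fibers, define
\[
\Sigma=\sum_c\sB(U),\qquad\Sigma'=\sum_c\sB(U'),\qquad W=\sum_c[a^2]W_a .
\]
Note that $W$ is a deformation.

Let $S\colon\tau\mapsto-1/\tau$ and $T\colon\tau\mapsto\tau+1$ act on $V$ by the reflections in $\phi_1-\phi_2-\phi_3-\phi_4$ and in $\phi_1$. These vectors make an angle $\pi/3$, so we obtain an action of $\SL_2(\bZ)$. A system of classes with coefficients in $\sQ$ is \emph{covariant of weight $k$} if its completion is invariant under the simultaneous action on the insertions and, in weight $k$, on $(\tau,Y)$.

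\begin{lem}\label{covariant}
The systems $F,\Sigma,\Sigma',W$ are covariant, of weights $\wt$, $\wt$, $\wt+2$, $\wt-2$. Moreover,
\[
\delta F=\sG F,\qquad\delta\Sigma=\sG\Sigma+\sum_c\sB'(U),\qquad\delta\Sigma'=\sG\Sigma'+\sum_c\sB'(U').
\]
\end{lem}

\begin{proof}
Substitute \eqref{top} into \eqref{feynman}. Each vertex now carries $A^{\rm top}$, a half $i$, and a character $\eta^{|w_v|}$. Record this by the 2-torsion point $z_v=\eta q^i$ of $\bC^*/q^{2\bZ}$. Only even powers $k^j$ of the flow on an edge survive gluing. If the ratio of the two endpoints is $\eta q^i$, the monomial $k^j$ is replaced by
\begin{equation}\label{eis}
\sum_{k,r\ge1,\ r\equiv i}\eta^kk^{j+1}q^{kr}+\frac{\delta_{i0}}2\reg\sum_{k\ge1}\eta^kk^{j+1}.
\end{equation}
Up to normalization, these are the Taylor coefficients at $\eta q^i$ of the regular part of the Weierstrass function, with $G_2(q^2)$ added when $j=0$. They have weight $j+2$, and $\SL_2(\bZ)$ permutes them as it permutes the 2-torsion points. Their image under $\delta$ is $\frac12$ if $j=0$, and $0$ otherwise. A leg of weight $0$ is twice an ordinary marking, so $\delta P=\sG P$.

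The value of $\sB$ on the same monomial, for $j>0$, is $D$ applied to \eqref{eis} with $j-2$ in place of $j$. For $j=0$, its values at $1,-1,q,-q$ are
\[
2G_2(q^2),\qquad4G_2(q^4)-2G_2(q^2),\qquad G_2(\pm q)-2G_2(q^2).
\]
These have weight $j+2$ and are permuted in the same way. Applying $\delta$ to them, and using $[\delta,D]=-2j$ in weight $j$ together with \eqref{beta}, gives the values of $\sB'$. This proves the formulas for $\delta$. The weights follow from the homogeneity of $A^{\rm top}$.

It remains to identify the action on insertions. Say that $H_0$ contains $\phi_1,\phi_2$. Vertices at $1,-1,q,-q$ pair their insertions with $\phi_1+\phi_2$, $\phi_1-\phi_2$, $\phi_3+\phi_4$, $\phi_3-\phi_4$. The element $S$ exchanges the second and third of these and fixes the others. This is the stated reflection, whichever singular fiber we use. Invariance under $T$ holds because the degree is congruent modulo 2 to the number of insertions of $\phi_1$.
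\end{proof}

\subsection{Restriction to the boundary}

\begin{prop}\label{defect}
We have $\sE Z=\Sigma$ and $(\sD-D)Z=\Sigma'$.
\end{prop}

\begin{proof}
Twisted nodes map to orbifold points, so they split exactly. For the others, let $\sigma_1,\dots,\sigma_4$ be the sections of the coarse surface of $\cP$, and put $\varpi=\frac14(\sum\sigma_k+\text{fiber})$. Then $\varpi\cdot\sigma_k=0$, and $\varpi$ has degree $\frac12$ on each half. On the resolved fiber square of this surface, the diagonal has class
\[
\varpi_x+\varpi_y+\sum_c\sum_{i,j}4b_{ij}[H_i\times H_j].
\]
One checks this on curves in the fibers and on the section $(\sigma_1,\sigma_2)$.

The divisor $H_i\times H_j$ contributes $\frac14P^{xy}_{ij}(0,0)$. The terms of the second kind in (V1) replace the factor $kq^{kr}$ of one edge in \eqref{feynman} by $rq^{kr}$. So, at an untwisted node,
\[
\xi^*Z=Z(\varpi,1)+Z(1,\varpi)+\sum_c\sB(P^{xy}).
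\]
Apply this to the tail defining $\pt$. That tail is always contracted to one of the sections, and $\varpi\cdot\sigma_k=0$. Hence
\begin{equation}\label{ptvarpi}
Z(\dots,\pt)=Z(\dots,\varpi)+\sum_c\sB(P^x\otimes t).
\end{equation}
Eliminating $\varpi$ gives the first formula. The divisor equation for $\varpi$ gives the second.
\end{proof}

\begin{rem}
When both components are tails, we find that the degree of $Z_{0,4}$ over $\barM_{0,4}$ is $3\sB(t\otimes t)=6G_2(q^2)$. This equals the corresponding invariant of a fixed pillowcase \cite{st}, as one expects on passing to dual isogenies.
\end{rem}

\subsection{The anomaly}

\begin{prop}\label{anomaly}
We have $\sE W=\sum_c\sB'(U)$ and $(\sD-D)W=\sum_c\sB'(U')$.
\end{prop}

\begin{proof}
Fix a singular fiber and an even $a>0$. Let $P^a$ be \eqref{feynman} with one leg of weight $a$ in either half, so that $W_a=\pi_*P^a$. Twisted nodes split exactly by \eqref{twisted}, so we consider untwisted ones.

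\emph{Step 1: the boundary formula.} In $\xi^*P^a$, the node is either an edge of $\Gamma$ or lies inside a vertex. In the first case we get the factor $-\psi_x-\psi_y$ and apply \eqref{psi}. In the second we apply \eqref{cut}. Either way a vertex $v_0$ detaches from one of the halves, and its sheets move along the circle.

If the node has flow $k\ne0$, the coefficient is the rate of change of
\[
\ell=(\text{distance travelled by the edge})/|k| .
\]
If the flow is zero, the coefficient is $\max(|h_x|,|h_y|)$ after forgetting the chosen preimages. An insertion of $\varpi$, that is, of half a point of $H$, equals $\frac12\sum_\Phi|h_x|[\Phi]$. After subtracting this at $x$ and at $y$, the coefficient is the rate of change of
\[
\ell=\tfrac12(\text{distance between the images of $x$ and $y$ in }[0,1]).
\]
This description also holds when $x$ and $y$ lie in different halves.

Each configuration with $v_0$ between the halves arises twice, once from each side, with opposite rates of change. If the leg of weight $a$ is not on $v_0$, then balancing shows that the degree $d=\sum k_er_e$ is the same on both sides, and the two terms cancel. Otherwise, let $s\in(\nu,\nu+1)$ be the position of the sheet carrying the leg, with $\nu$ taken modulo 2. We obtain
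\begin{equation}\label{dirichlet}
\xi^*P^a=P^a(\varpi,1)+P^a(1,\varpi)+\sum_\Phi\frac{d\ell}{ds}\bigl(q^{d(\nu)}-q^{d(\nu+1)}\bigr)[\Phi].
\end{equation}
We now forget the leg.

\emph{Step 2: $v_0$ becomes unstable.} First suppose that $v_0$ subdivides the edge $xy$, with flow $k$ before it and $k+a$ after it, where $k\ne0,-a$. Then $d\ell/ds=\frac1k-\frac1{k+a}$. Multiplying by the factor $|k(k+a)|$ in $[\Phi]$ gives $a\sgn(k(k+a))$. The sum over the positions of $v_0$ telescopes. Write $f=P^{xy}_{ij}$, and let $r$ be the distance between the ends of the edge on the universal cover of the circle. The contributions, divided by $a$, are:
\[
\begin{array}{ll}
f(k,k+a)\,(q^{(k+a)r}-q^{kr})&\text{for flows }k,\ k+a,\text{ with }k>0;\\[2pt]
f(k+a,k)\,(q^{(k+a)r}-q^{kr})&\text{for flows }-k-a,\ -k,\text{ with }k>0;\\[2pt]
f(k,a-k)\,(q^{kr}+q^{(a-k)r})&\text{for flows }-k,\ a-k,\text{ with }0<k<a.
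\end{array}
\]
In the last case $r=0$ also occurs, and contributes $f(k,a-k)$ once.

The other possibility is that the node has flow zero, and $v_0$ carries $x$ (or $y$), the leg, and one edge of flow $a$. Then $d\ell/ds=\frac12(-1)^{\nu-j}$, and the contribution is
\[
\frac a4(-1)^{i-j}\frac{1-q^a}{1+q^a}\,f(a,0),
\]
and likewise with $f(0,a)$.

To add these up, put $\kappa=\frac a2\frac{1+q^a}{1-q^a}$ and
\begin{align*}
\sB_a(f)={}&\sum_i\sideset{}{''}\sum_{0\le k\le a}f_{ii}(k,a-k)\\
&+\sum_{i,j,k,r}q^{kr}\bigl(f_{ij}(k-a,k)+f_{ij}(k,k-a)-f_{ij}(k+a,k)-f_{ij}(k,k+a)\bigr),
\end{align*}
where $\sum''$ gives the two end terms weight $\frac12$. The three displayed cases give all of $a\sB_a$, except for these end terms and the terms $f(0,a),f(a,0)$ at $k=a$. Since
\[
\frac{\delta_{ij}}2+\sum_{r\ge1,\ r\equiv i-j}q^{ar}=\frac14\Bigl(\frac{1+q^a}{1-q^a}+(-1)^{i-j}\frac{1-q^a}{1+q^a}\Bigr),
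\]
the total of this step is
\begin{equation}\label{unstable}
a\sB_a(P^{xy})-\kappa\sum_i\bigl(P^x_i(a)+P^y_i(a)\bigr).
\end{equation}

\emph{Step 3: $v_0$ remains stable.} We show that these terms contribute $O(a^3)$ to $\sE W_a$ and to $\sD W_a$. Fix the graph of the normalized curve and the vertex $v_0$. By (V3), the class is $a^2$ times a quasi-polynomial in the flows entering the sheet at $s$; we use balancing to eliminate $a$ from this quasi-polynomial.

An edge arriving from the position $h\in\bZ$ has flow $k$ of the sign of $s-h$, and adds $k(s-h)$ to the degree. An edge from the other sheet, with midpoint $h$, adds $2k(s-h)$. All other edges are independent of $s$. So, on a monomial $f(k)$, we attach to an edge of the first two types the series
\[
\sum_h\ \sum_{\sgn k=\sgn(s-h)}|k|f(k)(zq^{-h})^{nk},\qquad n=1\text{ or }2 .
\]
Let $R_\nu(z)$ be the product over all edges for $s\in(\nu,\nu+1)$, including the factor $d\ell/ds$. We have $R_{\nu+2}(q^2z)=R_\nu(z)$, so the contribution to \eqref{dirichlet} is
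\begin{equation}\label{jump}
a^2\sum_{\nu=0,1}q^{a\nu}\,[z^a](R_\nu-R_{\nu-1}).
\end{equation}

When $s$ crosses $h$, the series of an edge other than $xy$ changes by $\sum_{k\in\bZ}kf(k)(zq^{-h})^{nk}$. A sum of this kind over all of $\bZ$ is the difference between the two expansions of a rational function. So these series are Laurent expansions of a single meromorphic function on $\bC^*/q^{2\bZ}$, with poles at the 2-torsion points.

For the edge $xy$, the factor $|k|$ becomes $n\sgn(k)$, and the term $k=0$ is missing from the change. We check that the missing terms cancel. Let $f_0$ be the class in which $x$ and $y$ are ordinary markings.
\begin{itemize}
\item In $\sE W_a$, suppose that $x$ lies on $v_0$ and $y$ lies in $H_j$. The edge $xy$ misses $2f_0$ if $h\equiv j$, and nothing otherwise. The edge from $x$ to the tail defining $\pt$ misses $f_0$, and is subtracted. In total $(-1)^{h-j}f_0$ is missing. This is exactly the change in the term $\frac12(-1)^{\nu-j}f_0$ with flow zero. (For the tail, the terms with flow zero cancel between the two halves.)
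\item In $\sE W_a$, suppose that $x$ and $y$ both lie on $v_0$. The missing terms are $2f_0-f_0-f_0=0$.
\item In $\sD W_a$, the missing term is the pushforward of $f_0$ forgetting $x$. It vanishes, because $f_0$ is a pullback, or else $v_0$ is rational with four special points and $f_0=0$.
\end{itemize}
Thus, in both combinations, the $R_\nu$ are expansions of one elliptic function $R$. Then \eqref{jump} equals
\[
-a^2\sum_{z_0=\pm1,\pm q}\Res_{z=z_0}(z/z_0)^{-a}R(z)\frac{dz}z .
\]
The sum is a polynomial in $a$, and it vanishes at $a=0$ by the residue theorem.

\emph{Step 4: conclusion.} We have $\pi_*P^a(\varpi)=(D+\kappa)P^a$. Indeed, by the divisor equation an edge contributes $k/2$ at each end and $k$ at each of its $r-1$ unstable components, so $kr$ in all. The leg contributes $a/2$ at its vertex. It contributes a further $\sum_{r\ge1}aq^{ar}$ when it shares a trivalent vertex with the new marking. In particular, the tail defining $\pt$, with the leg and an insertion of $\varpi$, has degree $2\kappa$.

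Apply \eqref{dirichlet} and \eqref{unstable} to this tail. The two terms $\pm2\kappa F(\dots,1)$ cancel. Up to the terms of Step 3, we get
\[
W_a(\dots,\pt)=W_a(\dots,\varpi)-\kappa\sum_iP_i^x(a)+a\sB_a(P^x\otimes t).
\]
The remaining terms with $\varpi$ and $\kappa$ now cancel, leaving
\[
\sE W_a=a\sB_a(U)+O(a^3),\qquad(\sD-D)W_a=a\sB_a(U')+O(a^3).
\]
Finally, $\sB_a=a\sB'+O(a^2)$, and we take the coefficient of $a^2$.
\end{proof}

\section{Quasimodularity for the pillowcase}\label{rigid}

\subsection{Genus 0}

By Satake--Takahashi \cite[Theorem 2.1]{st}, the genus 0 potential of the pillowcase is the classical cubic plus a quartic in $s=\sum s_k\phi_k$. The quartic is $-\frac1{96}\sum s_k^4+q\,s_1s_2s_3s_4+O(q^2)$. The invariants $\langle\phi_1,\phi_1,\phi_k,\phi_l\rangle=\delta_{kl}c_k$ are given by
\begin{equation}\label{ck}
c_1=6G_2(q^4),\qquad c_k=2G_2(q^2)-2G_2(q^4)\quad(k\ne1).
\end{equation}

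\begin{lem}\label{semisimple}
For every $\tau_0\in\fH$, the quantum product at $(s,\tau_0)$ is semisimple for general $s$.
\end{lem}

\begin{proof}
At $q=0$, the relations are $\phi_k^2=\frac12(\pt-s_k\phi_k)$ and $\phi_k\phi_l=\pt\phi_k=\pt^2=0$ for $k\ne l$. The spectrum consists of four reduced points and a double point with coordinate $\pt$. Near the double point, $\pt^2$ is $q$ times a unit. So the product is generically semisimple.

Let $\mathfrak e$ be the Euler field, and let $\mathfrak d=\prod_{i<j}(u_i-u_j)^2$ be the discriminant of multiplication by $\mathfrak e$. The eigenvalues $u_i$ are canonical coordinates, so $\mathfrak d\ne0$. Moreover, $\mathfrak e\star\mathfrak e=\sum u_i^2\partial_{u_i}$ sends $\mathfrak d$ to $10(\sum u_i)\mathfrak d$, and is therefore tangent to its zero divisor. At $(s,\tau_0)$, the $\pt$-component of $\mathfrak e\star\mathfrak e$ is $\frac18\sum s_k^2$. Hence $\mathfrak d$ does not vanish identically on $\tau=\tau_0$.
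\end{proof}

\subsection{Deformations which split exactly}

For a Chow group $A$, we consider two kinds of coefficients:
\[
\text{(I)}\quad A\otimes\cO(\fH),\qquad\qquad\text{(II)}\quad A[[q]]\big/A\otimes\cO(\{|q|<1\}).
\]
Both are $\sQ$-modules on which $D$ and all correspondences act. In both, an element is zero if its localization at every $\tau_0\in\fH$ is zero. Lemma \ref{vanish} holds with these coefficients, since it was proved by identities between correspondences.

In this subsection, $\Theta$ is a deformation, defined in genus at most $g$, with coefficients of either kind. We assume that $\sE\Theta=0$ and that $\Theta$ vanishes in genus less than $g$. Restricting to tails shows that $F+\varepsilon\Theta$ satisfies the splitting axiom for all insertions in $V$.

\begin{lem}\label{genus0}
If $g=0$, then $\Theta=0$.
\end{lem}

\begin{proof}
Classes on $\barM_{0,n}$ are detected by boundary strata, so it suffices to show that all integrals of $\Theta$ vanish. By dimension, only the insertions $(\phi_i,\phi_j,\pt,\dots,\pt)$ and $(1,\pt,\dots,\pt)$ can contribute. Let $h_{ij}$ be the generating series of the former, with one $\pt$ distinguished. The WDVV equation at $s=0$ says that $\delta_{ij}h_{kl}+h_{ij}\delta_{kl}$ is symmetric in all four indices. Hence $h=0$. The unit axiom leaves only $\Theta(1,\pt,\pt)$. This is a restriction of $\frac12\sum_k\pi^*\Theta(\phi_k,\phi_k,\pt)=0$.
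\end{proof}

Now let $g\ge1$. The preimage of a diagonal $\Delta_{12}$ in a Hassett space is the sum of the divisors of tails containing the markings 1 and 2. By splitting,
\begin{equation}\label{diag}
\Delta_{12}^*\Theta^\flat(v_1,\dots,v_n)=\sum_{I\supset\{1,2\}}\Delta_{I*}\Theta^\flat\bigl(\langle v_I\rangle,v_{I^c}\bigr).
\end{equation}
Here $\langle v_I\rangle\in V$ is dual to the genus 0 invariant $\langle v_I,-\rangle$, and $\Delta_I$ is the inclusion into $\Delta_{12}$ of the locus where all markings in $I$ coincide. For $\mathbf m=(m_1,\dots,m_4)$, write
\[
\Theta_{\mathbf m}=\Theta^\flat(1,\phi_1^{m_1},\dots,\phi_4^{m_4})
\]
in genus $g$.

\begin{lem}\label{detect}
If all $\Theta_{\mathbf m}$ vanish, then $\Theta=0$.
\end{lem}

\begin{proof}
We have $\langle\phi_1,\phi_1\rangle=\frac12\pt$, while $\langle v_I\rangle\in V_0$ for $|I|>2$. So \eqref{diag} gives $\Theta^\flat=0$ by induction on the number of insertions of $\pt$. By induction on $n$, the class $\Theta$ vanishes on the contracted divisors. By Lemma \ref{support}, it is then the pullback of $\Theta^\flat$.
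\end{proof}

\begin{prop}\label{total}
The pushforward of $\Theta^\flat$ to $\barM^\flat_{g,n}$ is zero. Consequently, for fixed $m_2,m_3,m_4$, we have $\Theta_{\mathbf m}=0$ for large $m_1$.
\end{prop}

\begin{proof}
The second statement follows from the first and Lemma \ref{vanish}(b). For the first, localize at $\tau_0$ and choose $s$ as in Lemma \ref{semisimple}. After a faithfully flat extension of the local ring, the quantum product at $s$ has a basis of idempotents $e_i$. On $\barM^\flat_{g,n}$, for $n\ge1$, put
\[
\theta(v)=\sum_{k\ge0}\frac1{k!}\pi_*\Theta^\flat(v,s^k),
\]
and define $f$ in the same way from $F$. The sums are finite for dimension reasons. Since $\theta$ is polynomial in $s$, and $s$ is general, it suffices to show that $\theta=0$.

The system $\theta$ satisfies the unit axiom, vanishes on the nodal locus, and satisfies \eqref{diag} with the genus 0 invariants at $s$. Consider the operator
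\[
(\sH\theta)(v)=\Bigl(\operatorname{codim}+1-g-\sum_j\deg v_j\Bigr)\theta(v)+\pi_*\theta(v,s/2).
\]
The codimensions of $F$ and $\Theta$ give $\sH f=0$ and $\sH\theta=-\theta$.

Suppose that $\theta\ne0$, and let $\theta^c$ be its part of least codimension $c$. By \eqref{diag}, restricting $\theta^c$ to a diagonal multiplies the insertions. If $i\ne j$, then $\theta^c(e_i,e_j,\dots)=0$: after adding $N$ insertions of $e_j$ the class vanishes by Lemma \ref{vanish}(a), and we can merge them again. By the unit axiom, $\theta^c(e_i,\dots,e_i)$ is therefore the pullback of $\gamma=\theta^c(e_i)$ along any of the projections. Choose $i$ with $\gamma\ne0$.

The codimension 0 part $\lambda$ of $f(e_i)$ is a power of the norm of $e_i$, so it is a unit. The system $\theta'=\theta-\lambda^{-1}\gamma f$ again satisfies the unit axiom and \eqref{diag}, and vanishes on the nodal locus. It vanishes in codimension less than $c$, and in codimension $c$ whenever one insertion is $e_i$.

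For $j\ne i$ and $N\ge3$, formula \eqref{diag} now shows that the codimension $c+1$ part of $\theta'(e_j,e_i^N)$ vanishes on $\Delta_{12}$. By Lemma \ref{vanish}(a), it is zero for large $N$. Write $s/2$ as a combination of $1$ and the $e_j$ with $j\ne i$. Since $\pi_*\pi^*=0$, the codimension $c$ part of $(\sH\theta')(e_i^N)$ vanishes. But this part is the pullback of $-(1+c)\gamma$, a contradiction.
\end{proof}

\begin{prop}\label{ode}
Suppose also that $\sD\Theta=D\Theta$. With coefficients {\rm(I)}, $\Theta$ is fixed by $T$. With coefficients {\rm(II)}, $\Theta=0$.
\end{prop}

\begin{proof}
Let $\Lambda$ restrict to the diagonal of two markings carrying $\phi_1$, and forget the resulting point. Let $\sL_k=\sum\Delta_{ij*}\pi^*$, summed over the pairs of markings carrying $\phi_k$. Apply \eqref{diag} with $v_1=v_2=\phi_1$. By dimension, only sets with $|I|\le4$ contribute. Writing $\mathbf e_k$ for the standard basis of $\bZ^4$, we get
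\begin{equation}\label{system}
\Lambda\Theta_{\mathbf m+2\mathbf e_1}=\frac12D\Theta_{\mathbf m}+2\sum_km_kc_k\Theta_{\mathbf m}+\sum_k(Dc_k)\,\sL_k\Theta_{\mathbf m-2\mathbf e_k}.
\end{equation}
By Proposition \ref{total}, bounding $m_2,m_3,m_4$ leaves a closed system with finitely many unknowns.

(I) Put $\widetilde\Theta_{\mathbf m}=q^{-m_1}\Theta_{\mathbf m}$. Then $\frac12D\widetilde\Theta$ is a combination of the $\widetilde\Theta$ with coefficients
\[
q^2,\qquad\tfrac12+2c_1,\qquad q^{-2}Dc_1,\qquad c_k,\ Dc_k\quad(k\ne1).
\]
By \eqref{ck}, all of these are holomorphic functions of $q^2$ on the unit disc which vanish at $0$. So the system is nonsingular in the variable $q^2$, and $\widetilde\Theta_{\mathbf m}$ is a holomorphic function of $q^2$. This says that $T$ fixes $\Theta_{\mathbf m}$. Now apply Lemma \ref{detect} to $T\Theta-\Theta$.

(II) By induction on $m_2+m_3+m_4$, we may drop the terms $\sL_k$ with $k\ne1$. Lift the remaining unknowns to symmetric power series. They satisfy \eqref{system} up to errors which converge on the unit disc and take values in finite-dimensional spaces.

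Intersecting diagonals gives $\Lambda\sL_1-\sL_1\Lambda=2m_1+2-2g$ on symmetric classes. So, with $m_1$ bounded, finitely many classes generate a finite-dimensional space under $\Lambda$ and $\sL_1$. For large $d$, the system determines the coefficients of $q^d$ from the earlier ones and the errors. Hence all coefficients lie in a finite-dimensional space. Our series now solve a finite linear system whose only singularity on the disc is a simple pole at $0$. They therefore converge on the disc, and Lemma \ref{detect} gives $\Theta=0$.
\end{proof}

\subsection{The modular transformation}

\begin{thm}\label{pillow}
The system $Z$ has coefficients in $\sQ$, is covariant of weight $\wt$, and satisfies $\delta Z=\sG Z+W$.
\end{thm}

\begin{proof}
By Proposition \ref{defect} and Lemma \ref{covariant}, the image of $Z$ with coefficients (II) satisfies $\sE Z=0$ and $\sD Z=DZ$. Lemma \ref{genus0}, Proposition \ref{ode} and induction on the genus show that this image is zero. So each class in $Z$ converges for $|q|<1$ and takes values in a finite-dimensional space.

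Replace $F$ by $\widehat F$ in the definition of the operators, and consider the equations
\begin{equation}\label{completed}
\sE\widehat Z=\widehat\Sigma,\qquad(\sD-\widehat D)\widehat Z=\widehat\Sigma',\qquad\partial_Y\widehat Z=\sG\widehat Z+\widehat W
\end{equation}
for a deformation $\widehat Z$ with coefficients in $\cO(\fH)[Y]$. By Lemma \ref{covariant}, $\SL_2(\bZ)$ acts on their solutions. The third equation is triangular in $(g,n)$, so it has a unique polynomial solution with $\widehat Z|_{Y=0}=Z$. We claim that this solution satisfies the other two.

For any collection $\Omega$, the excess intersection formula gives
\[
\xi^*\sG\Omega=\sG\xi^*\Omega-2(\psi_x+\psi_y)\Omega(1,1).
\]
On the right, $\sG$ attaches one more edge, using copies of $\Omega$. For the tail defining $\pt$, this reads $(\sG\Omega)(\pt)=\sG(\Omega(\pt))-2\psi\,\Omega(1)$. So the $\psi$ terms cancel in the derivative of $\sE$ along $\sG$.

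Pushing forward the last formula gives $\sD\sG\Omega=\sG\sD\Omega-2\wt\cdot\,\Omega$. Here the $\psi$ term contributes $-2(2g-2+n)$, and each ordinary marking contributes $2$ through $\Omega_{0,3}(\pt,1,1)=1$. This matches $[\partial_Y,\widehat D]=-2\wt$. Taking $\Omega=\widehat F+\varepsilon\widehat Z$, we obtain
\[
\partial_Y\sE\widehat Z=\sG\sE\widehat Z+\sE\widehat W,\qquad
\partial_Y(\sD-\widehat D)\widehat Z=\sG(\sD-\widehat D)\widehat Z+(\sD-\widehat D)\widehat W .
\]
By Lemma \ref{covariant} and Proposition \ref{anomaly}, $\widehat\Sigma$ and $\widehat\Sigma'$ satisfy the same equations in $Y$. By Proposition \ref{defect}, the initial values agree. This proves the claim.

The solution $\widehat Z$ is fixed by $T$, by the parity of the degree. Suppose that it is invariant in genus less than $g$, and let $\gamma\in\SL_2(\bZ)$. The restriction of $\gamma\widehat Z-\widehat Z$ to $Y=0$ satisfies the hypotheses of Lemma \ref{genus0} or of Proposition \ref{ode}, so it is fixed by $T$. A solution of \eqref{completed} is determined by its value at $Y=0$. Hence $T\gamma\widehat Z=\gamma\widehat Z$ in genus $g$.

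Thus $\widehat Z$ is fixed in genus $g$ by every conjugate of $T$. These conjugates generate $\SL_2(\bZ)$, which completes the induction. Since $Z$ is holomorphic at $q=0$, it is quasimodular with completion $\widehat Z$.
\end{proof}

\begin{cor}\label{torus}
For $g\ge1$, let $N_{g,d}\in A^{g-1}(\barM_{g,1})$ be the class of degree $d$ stable maps to the expanded fibers of the universal curve over $\barM_{1,1}$, with the marking sent to the origin. Then $\sum_{d\ge0}N_{g,d}e^{2\pi id\tau}$ is a quasimodular form of weight $2g$ for $\SL_2(\bZ)$.
\end{cor}

\begin{proof}
Restrict to the component of $\cR_{g,1}$ where the cover is trivial. There, a map to $\cP$ of degree $2d$ is a map to $\mathcal E$ of degree $d$, up to sign. The class $\varpi$ pulls back to half the sum of the 2-torsion sections, plus a multiple of a fiber. The fiber contributes zero by (V2), and the sections contribute equally, by translation. So $Z(\varpi)$ is a nonzero multiple of our series.

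The sum $P^x$ vanishes on this component, so $Z(\varpi)=Z(\pt)$ by \eqref{ptvarpi}. Finally, $\sum_k\phi_k\otimes\phi_k$ is invariant under $\SL_2(\bZ)$, and we apply Theorem \ref{pillow}.
\end{proof}

\section{The $d$-elliptic locus on $\barM_g$}\label{final}

From now on, $q$ records the degree over a genus 1 target. We prove a statement which is suited to induction.

Consider stable maps to a varying curve $(E,y_1,\dots,y_b)$ of genus 1, relative to the $y_i$, where $b\ge0$. The source may be disconnected. Its components have genera $g_i\ge1$, and each has at least one marking. There are $n$ \emph{free} markings, and some \emph{relative} markings with prescribed ramification over the $y_i$. All other points over the $y_i$ are unmarked and unramified. When $b=0$, we divide by translation.

The free markings give an evaluation map to the Hassett space $\barM_{1,b|n}$ with $b$ heavy and $n$ light points. Its tautological classes are spanned by the images of the boundary strata of $\barM_{1,b+n}$. Given such a class $\alpha$, let $G(\alpha)$ be the series obtained by inserting $\alpha$ and a monomial in the cotangent classes at the free markings, pushing forward to $\prod_i\barM_{g_i,n_i}$, and summing over the degree.

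\begin{prop}\label{relative}
Every series $G(\alpha)$ lies in $A^*(\prod_i\barM_{g_i,n_i})\otimes\Qmod$.
\end{prop}

\subsection{The case $b=0$}

No marking lies on an unstable component, so the cotangent classes are pulled back from the moduli of curves and may be ignored. The class $\alpha$ is a combination of partial diagonals and of strata of cycles of rational curves.

\subsubsection{Contribution from singular targets}

For a stratum of cycles, the degeneration formula gives one rubber space for each component of the target. By (V2), each contributes a single double ramification cycle. We get a finite sum, over graphs with ordered vertices, of series
\begin{equation}\label{necklace}
\sum_{k_e,r_e}\prod_ek_eq^{k_er_e}\prod_v\DR(w_v).
\end{equation}
The flows $k_e\ge1$ are balanced, and $r_e$ is the number of times that $e$ crosses a fixed node of the target. The value $r_e=0$ is allowed only for an edge going forward in the order. We will also need \eqref{necklace} with an extra factor $r_e/k_e$ on one edge.

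Both series are quasimodular. To see this, expand the $\DR$ cycles in monomials by (V3), and impose balancing by taking the constant term in variables $\zeta_v$. Let $\vartheta$ be the odd Jacobi theta function. Up to adding a quasimodular form, an edge between $v\ne v'$ contributes $(\zeta\partial_\zeta)^j\log\vartheta$ at $\zeta=\zeta_v/\zeta_{v'}$, for some $j\ge2$. The special edge contributes $(\zeta\partial_\zeta)^jq\partial_q\log\vartheta$, for some $j\ge0$. By the heat equation, this is a polynomial in the $\zeta$-derivatives of $\log\vartheta$. Loops contribute quasimodular forms, since odd powers of their flows cancel.

By \cite[Theorem 5.8]{gm}, the constant term of a polynomial in these derivatives, expanded according to any order of the variables, is quasimodular. See also \cite[Appendix A]{op}.

\subsubsection{Contribution from diagonals}

Write a partial diagonal as a product of divisors $\Delta_{xy}$ indexed by the edges of a forest. We use induction on the number of factors. If there are none, then $G(1)$ vanishes for a disconnected source by (V2). For a connected source, it is a pullback of the series of Corollary \ref{torus}.

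Otherwise, write $\alpha=\alpha'\Delta_{xy}$, where $\alpha'$ does not involve $y$. Add a marking $x'$ to the component containing $x$. The series $G(\alpha)$ is the restriction of $G(\alpha'\Delta_{x'y})$ to the divisor where $x$ and $x'$ collide, because the rational tail carrying them is contracted.

Now let $\xi$ glue $x'$ to $y$. By (V1), the difference $\xi^*G(\alpha')-G(\alpha'\Delta_{x'y})$ is the contribution of the nodal target, with the factor $r/k$ on the glued edge. The normalization of the nodal divisor in the Hassett space is a Losev--Manin space. Its Chow groups are spanned by toric strata, so we may expand the restriction of $\alpha'$ in these. The difference is therefore a combination of the series \eqref{necklace} with one special edge. By induction, $G(\alpha)$ is quasimodular.

\subsection{Removing a relative point}

Let $b\ge1$, and let $\mu=(\mu_1,\dots,\mu_l)$ be the ramification indices of the markings over $y_b$. We use induction on
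\[
\Bigl(b,\ n,\ \sum_i(2g_i-2),\ l,\ \sum_j\mu_j\Bigr)
\]
in lexicographic order.

We will split off a rational component of the target at $y_b$. Over it, every source component other than a trivial sheet carries a marking or uses up part of the total ramification $\sum(2g_i-2)$. This bounds the number, genera and degrees of these components independently of $d$. So the degeneration formula is a finite sum of series $G$ for the genus 1 part, glued to classes which do not depend on $d$. An empty genus 1 part gives a constant.

By the blow-up formula for $\barM_{1,b|n}\to\barM_{1,b-1|n+1}$, the class $\alpha$ is a sum of a tautological pullback and of tautological classes on the exceptional divisors. On an exceptional divisor, $y_b$ and some free markings lie on a rational tail. The genus 1 part then has fewer free markings, and induction applies. So we may assume that $\alpha$ is a pullback.

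Drop the relative condition at $y_b$. Replace the $l$ markings over it by free markings $x_j$, with insertions $\psi_{x_j}^{\mu_j-1}\operatorname{ev}_{x_j}^*[y_b]$. The point $y_b$ now moves freely on the target, so we may integrate it out. The result is a series $G$ with $b-1$ relative points, and it is quasimodular by induction.

We compute the same series by degenerating to the normal cone of $y_b$, with the $x_j$ on the new component $\bP^1$. The classes from this component are polynomials in the cotangent class at $y_b$, which we absorb into $\alpha$. Terms in which the genus 1 part has smaller $n$ or smaller $\sum(2g_i-2)$ are quasimodular by induction.

In the other terms, each component over $\bP^1$ which meets the genus 1 part is rational and meets it once. If such a component is unmarked, then by dimension it contributes only in degree 1. So the genus 1 part has at most $l$ markings over $y_b$. If it has exactly $l$, then each $x_j$ lies on its own component, whose degree is at most $\mu_j$ by dimension.

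The only term not covered by induction is the one in which these degrees equal $\mu_j$. Each component then contributes $1/\mu_j!$ \cite{okp}, with gluing multiplicity $\mu_j$. This term is a nonzero multiple of $G(\alpha)$, and Proposition \ref{relative} follows. \qed

\subsection{The class of the admissible locus}

\begin{proof}[Proof of Theorem \ref{general}]
Apply Proposition \ref{relative} to a connected source with no free markings. The prescribed ramification accounts for all of $2g-2$. So there are no contracted components and no further branch points, and the relative stable maps are admissible covers. They are unobstructed, and covers of smooth curves are dense among them. Hence the virtual class pushes forward to the fundamental class of $\Adm_{g/1,d}(\mu)$, and $G(\alpha)$ is the series in the theorem.
\end{proof}

\end{document}
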